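\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\TT{\mathbb T}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\sP{\mathsf P}
\newcommand\sR{\mathsf R}
\newcommand\sW{\mathsf W}
\newcommand\sC{\mathsf C}
\newcommand\sD{\mathsf D}
\newcommand\sS{\mathsf S}
\newcommand\sK{\mathsf K}
\newcommand\sx{\mathsf x}
\newcommand\sy{\mathsf y}
\newcommand\fd{\mathfrak d}
\newcommand\Op{\operatorname{Op}}
\newcommand\Tr{\operatorname{Tr}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Hyperbolic trapping without a spectral gap]{Hyperbolic Trapping on Asymptotically Hyperbolic Manifolds: Failure of the Spectral Gap at High Energy}
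\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension we construct a smooth, compactly supported perturbation of the hyperbolic metric whose trapped set is uniformly hyperbolic and which has resonances converging to the real axis. The construction also applies to the Euclidean metric. This disproves Zworski's conjecture that hyperbolic trapping always gives an essential spectral gap. The trapped set contains horseshoes and isotropic tori which together reproduce the revivals of the quantum cat map, with a loss smaller than any power of the frequency.
\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a smooth metric on $X=\RR^{n+1}$ which coincides with the hyperbolic metric outside a compact set, and let $\Delta$ be its positive Laplacian. The resolvent
$$R(\lambda)=(\Delta-n^2/4-\lambda^2)^{-1}:L^2_{\rm comp}(X)\to L^2_{\rm loc}(X)$$
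continues meromorphically from the upper half plane \cite{MM,DZ}, and its poles are called resonances. One says that $X$ has an \emph{essential spectral gap} if, for some $\gamma>0$, only finitely many resonances satisfy $\Im\lambda>-\gamma$.

At high energy $R(\lambda)$ is governed by the trapped set, the union of the geodesics in $S^*X$ that stay bounded in both time directions. When this set is empty, Chen and Hassell \cite{CH1} constructed the resolvent as a semiclassical Lagrangian distribution on any asymptotically hyperbolic manifold; see also \cite{MSV,Wang}. Their construction leads to restriction and Strichartz estimates \cite{CH2,Chen}. For even nontrapping metrics there is a gap of every size \cite{Vasy}.

The basic question left by this theory is how much of it survives when trapping is present but unstable. The trapped set is called \emph{hyperbolic} if, along it, the tangent bundle of $S^*X$ is the sum of the flow direction and two continuous invariant subbundles, which are uniformly exponentially contracted in forward and backward time respectively. Ikawa \cite{Ik} and Nonnenmacher and Zworski \cite{NZ} obtained a gap for hyperbolic trapped sets satisfying a pressure condition. Zworski \cite[Conjecture 3]{Zw} conjectured that hyperbolicity alone suffices.

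In dimension two the conjecture has been confirmed by means of the fractal uncertainty principle of Dyatlov and Zahl \cite{DZa}. Bourgain and Dyatlov \cite{BD} treated convex cocompact surfaces, Vacossin \cite{Vac} obstacles and potentials, and Tao \cite{Tao} negatively curved asymptotically hyperbolic surfaces. In higher dimensions there are gaps for quasi-Fuchsian manifolds \cite{Tao,JZZ}, based on Cohen's uncertainty principle \cite{Co}, and for a class of complex hyperbolic manifolds \cite{Cu}. Such results are the main input for Strichartz and restriction estimates in the presence of trapping \cite{BGH,HSTZ}.

We show that the conjecture is false for smooth Riemannian metrics.

\begin{theorem}\label{main}
For every sufficiently large $n$ there is a $C^\infty$ metric on $\RR^{n+1}$, equal to the hyperbolic metric outside a compact set, such that
\begin{itemize}
\item[(i)] the trapped set is compact and hyperbolic;
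\item[(ii)] there are resonances $\lambda_j$ with $\Re\lambda_j\to\infty$ and $\Im\lambda_j\to0$.
\end{itemize}
The same holds with the Euclidean metric in place of the hyperbolic one.
\end{theorem}

\begin{remark}
About the exterior region we use only the convexity of large spheres and polynomial bounds for the free cutoff resolvent in strips. We therefore write out the hyperbolic case alone.
\end{remark}

\begin{remark}
The dimension produced by the proof is in the tens of thousands, and the metric is not required to have negative curvature. We do not decide the conjecture in dimension three or in negative curvature. Nor do we decide whether a logarithmic resolvent bound holds on the real axis.
\end{remark}

Several ingredients have precedents. The arithmetic choice of frequencies is the one which gives the quantum cat map its short periods, as used by Faure, Nonnenmacher and De Bi\`evre \cite{FND}. Hyperbolic toral automorphisms appear inside geodesic flows in the work of Bolsinov and Taimanov \cite{BT}. Realizing a Hamiltonian system as a guiding centre motion is an idea of Klauder and Maraner \cite{KM}. We use the H\'enon horseshoe of Devaney and Nitecki \cite{DN}, and a subharmonicity principle going back to Vesentini \cite{Ve}. The model of Section~\ref{sec:model} is suggested by three standard devices of quantum information theory: data compression, phase kickback and uncomputation \cite{NC}.

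We proceed as follows. Section~\ref{sec:model} defines a hyperbolic symplectic map, and Section~\ref{sec:geom} places it in a geodesic flow. Section~\ref{sec:amp} computes its quantum amplitudes. In Section~\ref{sec:waves} we deduce the existence of slowly decaying waves, and then of resonances. An arithmetic lemma is proved in the appendix. We use the calculus of semiclassical pseudodifferential and Fourier integral operators as in \cite{Zbook}. We also use the cone criterion for hyperbolicity, and the resulting fact that hyperbolicity of the maximal invariant set in a compact region is a $C^1$-open condition on a flow \cite{KH}.

\section{The symplectic model}\label{sec:model}

\subsection{A quadratic ring}
Let $\beta=5+2\sqrt6$ and $\cO=\ZZ[\beta]$. A prime denotes Galois conjugation, so $\beta'=1/\beta$. Put $\fd=\beta-\beta'$ and $e(t)=e^{2\pi it}$. The map $a\mapsto(a,a')$ makes $\cO$ a lattice in $\RR^2$, and we give $\TT^2=\RR^2/\cO$ the sup norm. For $a\in\cO$,
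\begin{equation}\label{ring}
(a-a')/\fd\in\ZZ,\qquad |aa'|\ge1\ \text{ if }a\ne0.
\end{equation}
Let $N=51$, let $r$ be a large multiple of $90$, and set $B=\beta^r$. For multiples $m$ of $4N+1$ put
$$M=B^m,\qquad G=\cO/(M-1),\qquad \langle x,y\rangle=e\Big(\Tr\frac{xy}{(M-1)\fd}\Big).$$
Then $|G|=M-2+1/M$, the pairing on $G$ is perfect, conjugation acts on $G$, and $\langle x',y'\rangle=\langle x,y\rangle$. We use the same notation on $G^N$.

For $z\in G$ the points $\theta_s(z)=B^sz/(M-1)\in\TT^2$ form an $m$-periodic orbit. Choose $m$-periodic lifts within distance one of a fixed bounded fundamental domain. The \emph{digits} $a_s=B\theta_{s-1}-\theta_s$ of $z$ then lie in $\cO$, and
\begin{equation}\label{digits}
|a_s|\le C_0B,\qquad|a_s'|\le C_0,\qquad\sum_{s=1}^ma_sB^{-s}=z\ \text{ in }G,
\end{equation}
with an absolute constant $C_0\ge1$. Put $R_0=3C_0$, $\delta_0=1/(20R_0)$ and
$$\Omega=\{z\in G^N:\ |\theta_s(z_i)|\le\delta_0\text{ for all }s,i\}.$$
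This set is invariant under conjugation and change of sign. The next lemma, proved in the appendix, says that the Fourier transform of a suitable function on $\Omega$ can be indexed by a single copy of $G$.

\begin{lemma}\label{sparse}
For large $r$ there is a set $\mathcal A\subset\cO^N$ of digit vectors, of cardinality bounded independently of $r$, with the following property. For each $m$ there are a set $S\subset G^N$ and a homomorphism $\sigma:G^N\to G$, injective on $S$, such that
\begin{itemize}
\item[(a)] if $v\in S$, each of $\pm v,\pm v'$ has its digit vectors in $\mathcal A$ for all but $m/(8N+2)$ values of $s$;
\item[(b)] the positive semidefinite matrix
$$\sK(v,\tilde v)=|G|^{-N}\sum_{z\in\Omega}\langle v-\tilde v,z\rangle,\qquad v,\tilde v\in S,$$
has norm at least $M^{-o(1)}$ as $m\to\infty$.
\end{itemize}
\end{lemma}

\subsection{Rows and letters}\label{sec:letters}
A \emph{row} is a plane with symplectic form $d\xi\wedge dx$. A \emph{step} with exponent $\rho\in\mathbb N$ and digits $a,b\in\cO$ is the map
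$$(x,\xi)\mapsto(\beta^\rho x-a,\ \beta^{-\rho}\xi+b).$$
Each row carries a letter, which specifies the steps allowed in it. The exponent is $r$ unless stated otherwise.

$\bullet$ In a row $\sP$ both digits vanish.

$\bullet$ Rows $\sR$ and $\sW$ come in pairs with equal exponents, a \emph{reader} $(x_1,\xi_1)$ and a \emph{writer} $(x_2,\xi_2)$. We take $(x_1,\xi_2)$ modulo $\cO$, so that the pair is $T^*\TT^2$, and call it a \emph{torus}. Its step is the cotangent lift of multiplication by $\beta^\rho$. In local coordinates the digits are $(a,0)$ on the reader and $(0,-a')$ on the writer.

$\bullet$ A control row $\sC$ has a finite alphabet of symbols $(\rho,a,b)$ with $|a|\le\beta^\rho/8$, $|a'|\le1/8$ and $|b|\le1$. The intervals $\beta^{-\rho}(a+[-R_0,R_0])$ must be disjoint, and so must the intervals $b+\beta^{-\rho}[-R_0,R_0]$. Counting lattice points, there is room for $c\beta^\rho$ symbols for each of two given large exponents $\rho$, with $c>0$ absolute.

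$\bullet$ Rows $\sD$ come in groups of $N$, attached to two control rows. Fix a finite $\delta_0$-net $\mathcal N$ in the fundamental domain. A pair of control symbols encodes $(\omega,\tilde\omega)\in\mathcal N^{2N}$ together with one of $\lceil B\rceil$ labels. The $i$th row may then use the digits $(a,-a')$ for any $a=B\theta-\tilde\theta\in\cO$ with $\theta,\tilde\theta$ within $2\delta_0$ of $\omega_i,\tilde\omega_i$. The difference $c$ of two such $a$ has $|c|\le8\delta_0B$ and $|c'|\le8\delta_0$. By \eqref{ring}, if it is nonzero then
\begin{equation}\label{sep}
|c|>2R_0,\qquad|c'|>2R_0/B.
\end{equation}

$\bullet$ Rows $\sS$ come in groups of $N$, attached to one control row. A control symbol encodes two vectors $a,\tilde a\in\cO^N$ obeying the bounds in \eqref{digits}, and the group uses the digits $(a,-\tilde a')$. Every pair has a \emph{long} symbol, of exponent $(2N+1)r$. Every pair in $\mathcal A^2$ also has a \emph{short} symbol, of exponent $r/2$.

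The required alphabets exist when $r$ is large. We write $\sR_\ell$ or $\sW_\ell$ for $\ell$ consecutive rows of exponent $r/\ell$, and count this as one letter.

\subsection{Words}\label{sec:words}
The rows are arranged in cyclic words. Time will be divided into \emph{stages}, and between two stages the content of each row moves to the next row of its word. The content, followed in time, is called a \emph{thread}. Thus each thread performs the letters of its word in order, and all rows are occupied at all times.

Words also contain marks $\ominus$ and $\oplus$, which are matched in pairs of the same kind. When the threads $i,k$ pass a matched pair, they undergo the shear
\begin{align*}
\ominus&:\quad x_i\mapsto x_i\pm\xi_k,\quad x_k\mapsto x_k\pm\xi_i,\\
\oplus&:\quad \xi_i\mapsto\xi_i\pm x_k,\quad\xi_k\mapsto\xi_k\pm x_i.
\end{align*}
The shears $\ominus$ are performed first. The signs are fixed in Section~\ref{sec:eval}.

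There are $N$ words
\begin{equation}\label{mainword}
\mathsf J\ \oplus\sR_9\,\sD\,\sR_9\ominus\ \ \oplus\sW_9\,\sD\,\sW_9\ominus,
\end{equation}
where $\mathsf J$ runs over $N$ \emph{jobs} listed below. There are also $N$ copies of each of the words
\begin{equation}\label{auxword}
\oplus\,\sS\ominus\sW_5\,\sD\,\sW_5,\qquad\qquad\oplus\,\sS\ominus\sR_5\,\sD\,\sR_5.
\end{equation}
The first two marks in the $i$th word \eqref{mainword} are matched with those in the $i$th copy of the first word \eqref{auxword}. The last two are matched likewise with the second word \eqref{auxword}. This gives two \emph{circuits}, each having two groups $\sD$ and one group $\sS$. Each circuit is given $25$ jobs.
\begin{itemize}
\item Five jobs $\sW\sP\sC\sR\sR$ supply its five control rows.
\item The other twenty form $18$ tori, labelled by the odd numbers $3,5,\dots,15$ and the even numbers $14,16,\dots,34$. Sixteen jobs $\sW\sP\sR$ lead from the writer of torus $j$ to the reader of torus $j+2$. Two jobs $\sP\oplus\sP\sR$ end in the readers of $14$ and $3$. Their marks are matched with marks placed just before the readers of $13$ and $32$ respectively. Two jobs $\sW\sP\ominus\sP$ begin with the writers of $15$ and $34$. Their marks are matched with marks placed just after the writers of $16$ and $5$ respectively.
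\end{itemize}
The last job consists of $d+2$ rows $\sP$ with exponents $r,1,\dots,1,r-d$. It counts as two letters. Its $d$ rows of exponent $1$ are called \emph{slow}. Finally, each row $\sR$ or $\sW$ not yet paired receives a new partner of the same exponent, which forms a word by itself.

Let $q$ be the number of tori. We call all but the first $q$ slow rows \emph{normal}; these will be supplied by the geometry in Section~\ref{sec:geom}. The number $n_*$ of non-normal rows is an absolute constant. Given $n\ge4n_*+5$, we choose $d$ so that there are $n$ rows in all, and then take $r\ge50d$.

Let $F$ be the linear map of $\RR^{2n_*}$ which performs the shears and moves the threads, treating the last job as if it had only its first slow row. The rest of the motion is a cyclic permutation of the slow rows. After changing one sign if necessary, we write this permutation as $\exp A_0$, with $A_0$ skew-symmetric and acting in the same way on $x$ and $\xi$.

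\subsection{Branches}\label{sec:branches}
Let $\cP_1$ be the product of the tori and the other non-normal rows, and let $\cP_2=\RR^{2n_*}$. In both we restrict the non-periodic coordinates to $[-R_0,R_0]$. Let $D_0$ be the step with zero digits, taken with exponent $r$ on control rows.

We need a map $E_+$ from part of $\cP_2$ to $\cP_1$ which is the identity near the origin. Assign to each torus its own non-normal slow row $(\tilde x,\tilde\xi)$. Let $\Gamma(s)$ be a small embedded circle in the $(x_1,\tilde x)$ plane, with unit normal $\mathbf n(s)$. Let $\Gamma_1(s)$ be an embedded circle in $\TT^2$ transverse to the $\xi_2$ direction. Arrange that both curves equal $(s,0)$, and that $\mathbf n=(0,1)$, for small $s$. For small $\tau,\xi_2$ the map
$$\big(\Gamma(s)+\tau\mathbf n(s),\,\xi_2\big)\mapsto\big(\Gamma_1(s)+(0,\xi_2),\,\tau\big)\in\TT^2\times\RR_{\tilde x}$$
is a diffeomorphism onto its image. Define $E_+$ as the product over all tori of its cotangent lifts, times the identity. Define $E_-$ as the inverse of the map obtained in the same way with $x_1,\tilde x,\xi_2$ replaced by $\xi_2,\tilde\xi,x_1$.

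The \emph{branches} $\Phi_b$ of the model on $\cP=\cP_1\sqcup\cP_2$ are of seven types:
\begin{itemize}
\item all steps on $\cP_1$ allowed by Section~\ref{sec:letters}, in two copies, of types $0$ and $1$;
\item two copies of $D_0$ on $\cP_2$, called \emph{wait} and \emph{turn};
\item the three maps $D_0^{n_1}ED_0^{n_1}$ with $E=E_-,F,E_+$, where $n_1$ is large.
\end{itemize}
To separate the types, choose one row $\sP$ outside the last job, called the \emph{marker} row. For the $i$th type, $0\le i\le6$, subtract $i/10$ from its $x$ before applying the branch, and add $i/10$ to its $\xi$ afterwards. All branches are exact symplectic.

\begin{lemma}\label{model}
The sets $H_b=\cP\cap\Phi_b^{-1}\cP$ are compact and disjoint, and their images are disjoint. The maximal invariant set in $\bigcup H_b$ is hyperbolic and lies in the interior of $\bigcup H_b$. Each $d\Phi_b$ is null-homotopic as a map to the symplectic group.
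\end{lemma}

\begin{proof}
Consider the points in the domain of $E$ whose non-periodic $\xi$ coordinates vanish, and whose images have vanishing non-periodic $x$ coordinates. For $F$ this set is the origin. For $E_\pm$ it is the product of the circles in the zero section. Along it, $dE\{d\xi=0\}$ is transverse to $\{dx=0\}$. For $F$ this holds because $\ominus$ fixes $\{\xi=0\}$ and $\oplus$ takes it to a graph. For $E_\pm$ it follows from the transversality of $\Gamma_1$.

When $n_1$ is large, points of $H_b$ enter $E$ close to this compact set. Hence $H_b$ is compact, and $d\Phi_b$ strictly preserves and expands the cone $|d\xi|\le|dx|$, as does its inverse for the opposite cone. For the other branches these properties are clear.

Disjointness follows from the marker row, the control alphabets and \eqref{sep}. The non-periodic coordinates satisfy $|x|<2C_0$ on $H_b$ and $|\xi|<2C_0$ on its image, which gives the assertion about the interior. Finally, each factor of $dE_\pm$ is homotopic to a loop in $GL(3,\RR)\subset Sp(6,\RR)$, and such a loop is contractible in $Sp(6,\RR)$.
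\end{proof}

\subsection{Outline of proof}
Digits written into $\xi$ return in $x$, Fourier transformed, after one Ehrenfest time. We choose the frequency so that this time is the length of two letters. A letter $\sP$ loses amplitude, and a freely summed torus is neutral. A letter $\sD$ gains amplitude if all its digits add coherently, as they do in a revival of the cat map.

The cat map itself cannot occur in an exact symplectic manifold. Accordingly a group $\sD$ accepts only orbits in a narrow set, a translate of $\Omega$, which must be announced by its control rows. This restriction creates errors. By Lemma~\ref{sparse}, the errors of all $N$ rows fit into one element of $G$. The labelled tori carry that element, produce the control symbols from it, and use it to cancel the errors. Their cost does not depend on $N$, while the gain is proportional to $N$, and the two balance at $N=51$.

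The required choices of paths and phases depend only on $\delta\log(1/h)$ consecutive steps, where $1/h$ is the frequency and $\delta$ is arbitrarily small. This is why they can be imposed by perturbations of the metric that are small in every $C^\ell$.

\section{Geometry of the trapped set}\label{sec:geom}

\subsection{Suspension}
Let $\Theta$ be the Liouville form on $\cP$. Choose a smooth function $S_0$ with $\Phi_b^*\Theta=\Theta+dS_0$ on disjoint neighbourhoods $U_b$ of the $H_b$. Form an open manifold $W$ from the product of a neighbourhood of $\cP$ with $(-\frac12,\frac12)_t$, by adding $U_b\times\{\frac12\}$ and gluing it to $\Phi_b(U_b)\times\{-\frac12\}$. Let $W_0$ be the compact union of the $t$-segments from $H_b\times\{0\}$ to $\Phi_b(H_b)\times\{0\}$.

Let $\varphi(t)$ vanish for $t\le0$ and equal $1$ near $\frac12$. For small $\varepsilon$,
$$\alpha=dt+\varepsilon\big(\Theta+d(\varphi S_0)\big)$$
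is a contact form on $W$. Its Reeb field is $\varrho^{-1}\partial_t$, where $\varrho=\alpha(\partial_t)\in[\frac12,2]$.

Consider a metric $\alpha^2+\mathcal G$, where $\mathcal G$ is a metric on $\ker\alpha$. For a covector $p$ put $\pi=p|_{\ker\alpha}$. If $Y$ is a Reeb-invariant section of $\ker\alpha$, Hamilton's equations near the graph of $\alpha$ give
$$\frac d{ds}\pi(Y)=-d\alpha(\mathcal G^{-1}\pi,Y)+O(|\pi|^2).$$
Thus the graph is invariant and carries the Reeb flow. Its normal linearization is a linear Hamiltonian system whose Hamiltonian, a multiple of $\mathcal G^{-1}$, is an arbitrary positive definite form.

We claim that its monodromy over $H_b$ can be made equal to any prescribed constant symplectic matrix. Start with any $\mathcal G$. By the last part of Lemma~\ref{model}, we can modify the fundamental solution $Q(t,z)$, for $t$ in a compact subset of $(0,\frac12)$ and by a constant-in-$t$ right factor thereafter, to obtain that monodromy. Its Hamiltonian may cease to be positive on that compact set. Multiply $Q$ on the left by the standard rotation through the angle $j\psi(t)$, where $\psi$ increases from $0$ to $2\pi$ inside $(0,\frac12)$ and $\psi'>0$ on that set. For a large integer $j$ the Hamiltonian is positive again, and the monodromy is unchanged. This proves the claim. We choose the monodromy to be that of $n_*$ slow rows.

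By Lemma~\ref{model} again, $W$ is parallelizable. Hence, with $n_2=n-2n_*-1$, a neighbourhood of $W_0\times\{0\}$ in $W\times\RR^{n_2}_y$ embeds in $S^n$. Choose a metric $g_0$ on $S^n$ which near $W_0$ equals
$$\big(1+(\log\beta)^2|y|^2/\varrho\big)\alpha^2+\mathcal G+\varrho\,dy^2,$$
and extend $\varrho$ to $S^n$. The linearized equation for $y$ is $y_{tt}=(\log\beta)^2y$, which supplies $n_2$ more slow rows.

One adjustment is needed here. The three branches $D_0^{n_1}ED_0^{n_1}$ count as $2n_1$ steps. On these we lengthen the $t$-segments in $W$ by $2n_1-1$, so that $t$, which is defined modulo $1$, always advances by one per step.

Let $\mathcal K_0$ be the suspension of the invariant set of Lemma~\ref{model}, together with its time reverse. The normal variables are hyperbolic, so they vanish on any orbit along which they stay small. Thus $\mathcal K_0$ is hyperbolic for $g_0$, and is the maximal invariant set in a small neighbourhood of the graphs of $\pm\alpha$ over $W_0$.

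\subsection{Removing the other geodesics}
We add one dimension, in which all unwanted geodesics escape. Consider
\begin{equation}\label{henon}
u_{tt}=b(t)(u^2+\kappa u),
\end{equation}
where $b\ge0$ is smooth and $1$-periodic with mean $1$. When $b$ is replaced by a sum of delta functions and $\kappa=8$, the variable $v=u+5$ satisfies $v_{j+1}+v_{j-1}=v_j^2-15$. A bounded solution has $|v_j|\le5$, and hence $v_j^2\ge5$. So the bounded solutions form a hyperbolic set. The multipliers at $u=0$ are $\beta^{\pm1}$.

For any $b$, and $\kappa$ near $8$, a bounded solution of the inequality $u_{tt}\ge b(u^2+\kappa u)$ satisfies $|u|<40$. Indeed, convexity where $u>0$ gives $u\le0$. The right side is at least $-17b$, and is nonnegative for $u\le-9$; this forces $|u_t|\le26$. Integrating over a period, we find that $|u|\le13$ somewhere in each period. We may therefore fix a concentrated $b$, and $\kappa$ near $8$, such that the bounded solutions of \eqref{henon} form a hyperbolic set and the multipliers at $0$ are exactly $\beta^{\pm1}$.

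Let $\mathcal E\ge0$ be a symmetric $2$-tensor on $S^n$ whose nonzero null vectors are exactly the multiples of the Reeb field over $W_0$. Let $\chi_0\ge0$ be a cutoff to a neighbourhood of $W_0$, equal to $1$ near $W_0$. Let $\chi_1(u)\ge0$ vanish for $|u|\le40$ and equal $1$ for $|u|\ge50$. Put
$$k_u=\chi_0\,\varrho\,b(t)(u^2+\kappa u)\,dt^2+\Lambda\mathcal E+\chi_1(u)g_0.$$
In polar coordinates on $\RR^{n+1}$, with radial variable $w=\epsilon u$, define for $|u|\le U$
$$g=\varrho\,dw^2+g_w,\qquad g_w=g_0+2\epsilon^2\int_0^uk_{\tilde u}\,d\tilde u.$$
Here $U$ is large, then $\Lambda$ is large, and then $\epsilon$ is small. Continue $g_w$ in both directions with $\partial_wg_w>0$, letting $\varrho$ depend on $w$, so that $g$ is smooth at the origin and hyperbolic near infinity.

The level sets of $w$ are strictly convex outside $\{|u|<50\}$. So a trapped geodesic has $u\le50$, and it visits $\{|u|\le50\}$ at arbitrarily large positive and negative times. For $|u|\le U$, with $v$ the component of the velocity along $S^n$,
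\begin{equation}\label{ueq}
\frac d{ds}(\varrho\dot u)=k_u(v,v).
\end{equation}
The right side is bounded below independently of $\Lambda$, once $\epsilon$ is small. Hence $|\dot u|\le C$ while $|u|\le50$, since otherwise the geodesic would cross $u=50$. For $u\le-50$ the right side exceeds $\frac12$, so excursions there have bounded depth. Thus $|u|+|\dot u|\le C$ on the trapped set, with $C$ independent of $U,\Lambda,\epsilon$.

As $\epsilon\to0$ on this region, the flow converges in $C^\infty$ to the skew product of the geodesic flow of $g_0$ with \eqref{ueq}. On an orbit of the limit which stays in the region, the integral of $\mathcal E(v,v)$ over each unit interval is $O(1/\Lambda)$. For large $\Lambda$ its base orbit therefore stays near the graphs of $\pm\alpha$ over $W_0$, and so lies in $\mathcal K_0$. There \eqref{ueq} reduces to \eqref{henon}, by the bound $|u|<40$. The maximal invariant set of the limit is hyperbolic in both base and fibre, hence hyperbolic. It follows that the whole trapped set of $g$ is hyperbolic for small $\epsilon$.

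Since $\mathcal E(v,v)$ vanishes to second order, the graph of $\alpha$ over $W_0\times\{w=0\}$ is still invariant. The linearization in $w$ decouples from the other variables and supplies the last normal row. The symplectic neighbourhood theorem gives coordinates $(x,\xi)$ for all $n$ rows on the cross-section $\{t=0\}$ over $\cP$, near this graph, with symplectic form $\varepsilon\sum d\xi\wedge dx$.

\subsection{Moving the slow rows}
On the flow box of the branch \emph{turn}, transport the quadratic Hamiltonian generating $\exp A_0$ along the flow. Multiply it by a bump function of arclength with integral $1$, and extend it homogeneously of degree two. In each fibre there is a unique quadratic form with the same $2$-jet at $\alpha$, where $\alpha$ is extended to a neighbourhood of $W_0$. The difference vanishes to third order along the graph of $\alpha$. Add $1/n_0$ times this quadratic form, cut off near the flow box, to the metric Hamiltonian.

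This is a change of metric, and for large $n_0$ the trapped set remains hyperbolic. The orbits with vanishing slow coordinates are unchanged, and their linearized Poincar\'e map is composed with $\exp(A_0/n_0)$. We have proved the following.

\begin{proposition}\label{geom}
There is a metric $g$ on $\RR^{n+1}$, hyperbolic outside a compact set and with hyperbolic trapped set, whose Poincar\'e map over the interior of each $H_b$ differs from the model map by $O(|\nu|^2)$. Here $\nu$ denotes the slow coordinates. The model map is $\Phi_b$ times the corresponding steps on the normal rows, composed in the case of turn with $\exp(A_0/n_0)$.
\end{proposition}

\section{Amplitudes in the model}\label{sec:amp}

\subsection{Blocks and paths}
Fix a large integer $K$. A stage consists of the transition
$$E_-,\quad n_0\text{ waits},\quad F,\quad n_0\text{ turns},\quad E_+,$$
followed by $K$ \emph{blocks} of $m$ steps on $\cP_1$. We use $E_\pm$ only where they are the identity, so all maps are affine. A stage has $T_0=Km+2n_0+6n_1$ steps, and the shears lie at the midpoint of the transition. Measure length along a thread by the sum of the exponents. Each letter then has length $rT_0$. Put $L=2rT_0$, and define $h=\varepsilon\hbar$ by
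\begin{equation}\label{h}
\frac1{2\pi\hbar}=\frac{\beta^L}{\fd}.
\end{equation}

We consider $k$ stages, with $k$ a large multiple of $30$. There are $J=kK$ blocks. We let $m\to\infty$ with $K$ and $k$ fixed. In block $j$ we prescribe the sequence of types to be $1\cdots1\,0^{m_j}1$, where the $m_j$ are distinct integers in $(m/4,m/2)$.

The \emph{data} of a row in a block of length $l=\sum\rho_s$ are
$$\sx=\sum_sa_s\beta^{-(\rho_1+\dots+\rho_s)},\qquad\sy=\sum_sb_s\beta^{-(\rho_{s+1}+\dots+\rho_m)}.$$
The block acts on that row by $(x,\xi)\mapsto(\beta^l(x-\sx),\beta^{-l}\xi+\sy)$. A \emph{path} of a block is a choice of allowed steps subject to two conditions. Control rows must have $l=rm$; for a group $\sS$ this means exactly $m/(4N+1)$ long symbols. On a torus we record only $u=\sx\in\cO$, and require
\begin{equation}\label{small}
|u|\le c,\qquad|u'|\le c\beta^l,
\end{equation}
with $c$ a small constant. There are at least $c_1\beta^l$ such $u$, with $c_1>0$.

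For all paths, the quantities
\begin{equation}\label{bdd}
\sx,\quad\sy,\quad\beta^{-l}\sx',\quad\beta^{-l}\sy'
\end{equation}
are bounded. On tori of exponent $r$ and on rows $\sD$ we have $\sy=-\sx'$ in $G$. Distinct control words have distinct $\sx$, with $|\sx|\le\frac14$ and $|\sx'|\le M/4$. By \eqref{ring} they remain distinct in $G$. The same is true of the elements \eqref{small} when $l=rm$.

For a path $\mathbf p$, let $\kappa_{\mathbf p}$ be its affine map, including the preceding transition if there is one. Let $\mu_{\mathbf p}$ be its unitary quantization on $L^2(\RR^n)$ with Planck constant $\hbar$. A \emph{weight} for block $j$ is a function $g_j$ on its paths with $|g_j|\le1$.

\begin{proposition}\label{amp}
There is a constant $C$, independent of $K$ and $k$, such that for large $m$ there are weights with
\begin{equation}\label{sum}
\Big|\sum_{\mathbf p_1,\dots,\mathbf p_J}\prod_jg_j(\mathbf p_j)\,\big(\mu_{\mathbf p_J}\cdots\mu_{\mathbf p_1}1\big)(0)\Big|\ge h^C.
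\end{equation}
\end{proposition}

The rest of this section gives the proof. Any phase depending on a single block can be absorbed in a weight, and will be ignored. This includes all effects of the marker row.

\subsection{The phase}
The product in \eqref{sum} consists of dilations, the translations $e^{i\sx\hat\xi/\hbar}$ and $e^{i\sy x/\hbar}$, and the shears $e^{\pm ix_ix_k/\hbar}$ and $e^{\pm i\hat\xi_i\hat\xi_k/\hbar}$, where $\hat\xi=\hbar D_x$. Now $\hat\xi$ annihilates $1$, and $x$ annihilates evaluation at $0$. We may therefore compute the product by commuting $x$ to the left and $\hat\xi$ to the right. An earlier $x$ and a later $\hat\xi$ on one thread, at distance $D$, have commutator $i\hbar\beta^{-D}$.

Consequently the modulus is independent of the paths, and equals $1+o(1)$ times the product of $\beta^{-\rho/2}$ over all rows and steps. The phase is a sum over chains joining two data $\mathsf z,\tilde{\mathsf z}$. Each segment of a chain runs along a thread from a datum $\sy$ or a mark $\oplus$ to a later datum $\sx$ or mark $\ominus$. Consecutive segments meet at matched marks. By \eqref{h}, a chain of total length $D$ contributes
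$$e\big(\pm\beta^{L-D}\mathsf z\tilde{\mathsf z}/\fd\big).$$
The expansion converges because a segment between two marks is at least one letter long.

Let $l,\tilde l$ be the lengths of the two blocks. If $D\ge L$, the argument of $e$ is a quadratic form in the variables \eqref{bdd} with bounded coefficients. If $D+l+\tilde l\le L$, the same is true after conjugating by means of \eqref{ring}. Call all other chains \emph{links}. They can join only
\begin{itemize}
\item $\sy$ in one letter to $\sx$ two letters later on the same thread;
\item $\sx$ in the first letter after a mark $\oplus$ to $\sx$ in the second letter after its match;
\item $\sy$ in the first letter before a mark $\ominus$ to $\sy$ in the second letter before its match;
\item by way of a segment $\oplus\,\sS\,\ominus$, $\sx$ in the letter after the matching $\oplus$ to $\sy$ in the letter before the matching $\ominus$.
\end{itemize}
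Indeed, every other segment between marks is at least three letters long, and two segments $\oplus\,\sS\,\ominus$ already have length $L$.

Recall that $\sx=0$ in $\sP,\sW$ and $\sy=0$ in $\sP,\sR$. In the fourth case both letters are $\sR_9$ or both are $\sW_9$, so nothing is contributed. Every job begins with two letters having $\sx=0$ and ends with two having $\sy=0$. Inspection of the words now leaves exactly the following nontrivial links:
\begin{enumerate}
\item $\sW$ to $\sR$ in $\sW\sP\sR$; and $\sW$ to $\sC$, and $\sC$ to the last $\sR$, in $\sW\sP\sC\sR\sR$;
\item $\sS$ to $\sD$, and $\sD$ to the next $\sS$, in \eqref{auxword};
\item $\sS$ to $\sD$ of \eqref{mainword} through $\oplus$, and $\sD$ of \eqref{mainword} to $\sS$ through $\ominus$;
\item the pairs of tori $(13,14)$ and $(32,3)$ through $\oplus$, and $(15,16)$ and $(34,5)$ through $\ominus$.
\end{enumerate}
In (1) and (2), the $i$th block of one stage is linked to the $i$th block of the other. In (3) and (4) it is linked to the $(K+1-i)$th. In every case $D=L-rm$, so the contribution is $e(\pm M\mathsf z\tilde{\mathsf z}/\fd)$. Since $M=1$ in $G$,
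$$\langle\mathsf z,\tilde{\mathsf z}\rangle=e\Big(\frac{M^2\,\mathsf z\tilde{\mathsf z}}{(M-1)\fd}+\frac{M^{-2}\,\mathsf z'\tilde{\mathsf z}'}{(1-M^{-1})\fd}\Big).$$
Thus the link contributes $\langle\mathsf z,\tilde{\mathsf z}\rangle^{\pm1}$, up to another bounded quadratic form.

Let $\mathcal Q$ be the sum of all the bounded forms. On a box containing the variables \eqref{bdd}, the function $e(-\mathcal Q)$ has a Fourier expansion with $\ell^1$ norm bounded independently of $m$. Each term of this expansion is a product of weights. So, at the cost of a constant in the supremum over weights, we may drop $\mathcal Q$.

We may also let each torus variable of exponent $r$ range over all of $G$. Indeed, the constant function on $G$ is a bounded multiple of the average of the translates of the indicator of \eqref{small}. Translating the variables changes the links only by phases depending on single blocks.

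Finally we may number the stages cyclically, modulo $k$. To return to the original sum, fix the paths in the last ten stages in the most favourable way. This costs a factor $M^{-CK}\ge h^C$. No link spans more than nine stages, so the links that are added or removed become phases depending on single blocks.

It remains to make the cyclic sum at least $M^{-o(1)}$.

\subsection{Evaluation of the sum}\label{sec:eval}
Consider one circuit. Follow its labelled tori in time, writing $u_j$ for the variable of torus $j$ at stage $s+j$. We take the $i$th block when $j$ is even and the $(K+1-i)$th when $j$ is odd. Then continue with $s+30$ in place of $s$. This divides the variables into $30K$ closed \emph{strands}. The link between $u_j$ and $u_{j+2}$ is the symmetric perfect pairing $[u_j,u_{j+2}]=\langle u_j',u_{j+2}\rangle^{\pm1}$.

We put no weight on $u_9,u_{18},u_{24},u_{30}$. Summing over them gives $|G|^4$ and the relations
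$$u_{11}=-u_7,\quad u_{20}=-u_{16},\quad u_{26}=-u_{22},\quad u_{32}=-u_{28}.$$
Nor do we put any weight on $u_{14},u_{15},u_{34}$ or the following $u_3$. The first two appear only in
$$\langle u_{13},u_{14}\rangle^{\pm1}[u_{14},u_{16}]\qquad\text{and}\qquad[u_{13},u_{15}]\langle u_{15},u_{16}\rangle^{\pm1}.$$
Choose the signs of the shears so that both sums impose $u_{16}=u_{13}'$. In the same way the other two impose that the following $u_5$ equals $u_{32}'$. This gives another factor $|G|^4$.

By means of weights we require
$$u_5=\sigma(v),\qquad u_{13}=\sigma(\tilde v),\qquad u_{28}=-\sigma(\hat v)',\qquad v,\tilde v,\hat v\in S.$$
Then $u_{20}=-\sigma(\tilde v)'$, and the following $u_5$ is $\sigma(\hat v)$.

\emph{Control rows.} Suppose that a desired control word is a function of the labelled variables two stages earlier, and also of those two stages later. The writer in the job $\sW\sP\sC\sR\sR$ is linked only to the datum $\sx$ of the control word. Give it the weight inverse to the value of this link at the desired word. Its sum is then $|G|$ if the control word is the desired one, and $0$ otherwise. Treat the last reader in the same way; its sum is another $|G|$.

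\emph{The group $\sS$.} A given block of this group occurs at stage $s+18$ for one strand and at stage $s+30$ for another. We choose the control word which has $\sy=\tilde v$ for the first strand and $\sx=\hat v'$ for the second. These vectors are determined by $u_{16},u_{28}$, and also by $u_{20},u_{32}$. Such a word exists by Lemma~\ref{sparse}(a), after making enough additional symbols long.

\emph{The groups $\sD$.} The group in \eqref{mainword} acts at stage $s+9$, and is linked to the group $\sS$ at stages $s$ and $s+18$. If $z\in G^N$ is its datum $\sx$, these two links give $\langle v-\tilde v,z'\rangle$ for suitable signs of the shears. For $t\in G$ let $z_t\in G^N$ satisfy
$$\langle v,z_t'\rangle\,[\sigma(v),t]=1\qquad\text{for all }v\in G^N.$$
With $t=u_7=-u_{11}$, choose control words whose labels encode $t$ and whose net points follow the orbit of $z_t$ within $\delta_0$. Every $z\in z_t+\Omega$ then has an allowed string of digits. Let the weight select one string for each such $z$. The sum over $t$ and $z$ is
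$$\sum_{t\in G}\ \sum_{z\in z_t+\Omega}[\sigma(v-\tilde v),t]\,\langle v-\tilde v,z'\rangle=|G|^{N+1}\sK(v,\tilde v).$$
The group in \eqref{auxword} acts at stage $s+24$, and is linked to the group $\sS$ at stages $s+18$ and $s+30$. These links give $\langle\tilde v-\hat v,z\rangle^{\pm1}$. The same choices with $t=u_{22}$ yield $|G|^{N+1}\sK(\tilde v,\hat v)$.

Each strand therefore contributes $\Tr\sK^{k/15}\ge\|\sK\|^{k/15}\ge M^{-o(1)}$, times a power of $M$. To compute the power, note that for each stage and each block index, every letter of every word contributes $M^{-1/2}$ to the modulus. An unlabelled torus is neutral up to a constant: either it has no links, or it belongs to a control job and was summed above. For one circuit the remaining exponents are as follows.
\begin{center}
\begin{tabular}{lr}
the $18$ labelled tori & $-18$\\
the eight unweighted sums & $8$\\
$29$ letters $\sP$ and $5$ letters $\sC$ & $-17$\\
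$3N$ letters $\sD$ and $\sS$ & $-3N/2$\\
the two sums over $t$ and $z$ & $2N+2$
\end{tabular}
\end{center}
Their total is $N/2-25$. The last job contributes $-1$. Altogether the exponent is $N-51=0$. This proves Proposition~\ref{amp}.\qed

\section{Waves and resonances at high energy}\label{sec:waves}

The points of $\cP_1$ whose most recent types are $1\,0^{j}1$ have their marker coordinate $\xi$ in an interval $Y(j)$. Points with any other recent history have it at distance at least $cB^{-j-2}$ from $Y(j)$. By a \emph{slab} we mean a neighbourhood in $X$ of the part of $W$ with $0\le t\le\frac14$ lying over $Y(j)$, thin enough to avoid those other points. Call a metric \emph{admissible} if it is hyperbolic near infinity and equals the metric of Proposition~\ref{geom} near $W_0$, except in finitely many slabs. For large $m$, the orbits of Section~\ref{sec:amp} avoid those slabs. They cross the slab over $Y(m_j)$ only at the end of block $j$.

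Let $P=h^2(\Delta-n^2/4)/2$.

\begin{proposition}\label{slow}
Let an admissible metric and integers $\ell,\ell_1$ be given. For a sequence $h\to0$ there are admissible metrics $\tilde g$, converging to it in $C^\ell$, times $T\ge\ell_1\log(1/h)$, and unit vectors $f,f_1$ supported in a fixed neighbourhood of $W_0$, such that
$$\|(\tilde P-\tfrac12)f\|\le h^{1/2},\qquad|\langle e^{-iT\tilde P/h}f,f_1\rangle|\ge h^{1/4}.$$
\end{proposition}

The proof takes up the next three subsections. Put $\delta=1/K$, which will be small. Constants $C$ in exponents are independent of $K,k,m$. Each block has at most $h^{-C\delta}$ paths, and expands by at most $h^{-C\delta}$. Hence the usual calculus and Egorov's theorem apply to one block at a time, for symbols varying on any scale between $h^{0.49}$ and $1$. The number of blocks is independent of $h$.

\subsection{Cutoffs}
A sequence of paths determines a unique orbit $z_0,\dots,z_J$ of the maps $\kappa_{\mathbf p_j}$ with $\xi(z_0)=0$ and $x(z_J)=0$. We call it the \emph{classical orbit}. It is an affine function of the data, with bounded coefficients. At the end of a stage, let $\nu$ include also the coordinates of the thread about to become slow. The last job has no digits or marks, and $r\ge50d$, so
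\begin{equation}\label{nusmall}
\nu(z_j)=O(h^{0.49}).
\end{equation}

Take $\eta\ll1/J$. Split each weight according to the cube of side $\eta$ containing the data, and the interval of length $\eta$ containing the travel time of the path. To define this time, use the orbit of the block starting at $\xi=0$ and ending at $x=0$. Keeping the best combination of pieces loses only a power of $m$ in \eqref{sum}. Now each $z_j$ lies in a ball of radius $O(\eta)$ independent of the paths. Let $\chi_j$ be a cutoff equal to $1$ near this ball and supported in a ball of comparable size. For a path of block $j$ put
$$\chi_{\mathbf p}=\chi_{j-1}\cdot(\chi_j\circ\kappa_{\mathbf p}),\qquad A_j=\sum_{\mathbf p}g_j(\mathbf p)\,\mu_{\mathbf p}\Op(\chi_{\mathbf p}).$$

Points in the support of $\chi_{\mathbf p}$ follow the path $\mathbf p$, and pass through $E_\pm$ where these are the identity. Distinct supports are $h^{C\delta}$-separated, and so are their images. For tori this follows from \eqref{ring} and \eqref{small}. By almost orthogonality, $A_j=O(1)$. The travel time of a block has differential $\pm\varepsilon(\kappa_{\mathbf p}^*\Theta-\Theta)$ along $\nu=0$. So on all the supports it lies within $O(\eta)$ of a single number $t_j\ge m/2$.

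\subsection{Comparison with the manifold}
Near the cross-section, conjugate $P$ microlocally to $\frac12+hD_s$ on $L^2(\RR_s\times\RR^n)$, where $s$ is arclength. For a state $v$ localized to a short interval of $s$, put $\bar v=\int v\,ds$. The propagator commutes with $P$. Hence propagation along a path acts on $\bar v$, up to a common phase, by a unitary Fourier integral operator $\tilde\mu_{\mathbf p}$ quantizing the true Poincar\'e map. This is the transfer operator of \cite{SZ} at energy $\frac12$.

\begin{lemma}\label{compare}
On states microlocalized in $\operatorname{supp}\chi_{\mathbf p}\cap\{|\nu|\le h^{0.4}\}$ we have $\tilde\mu_{\mathbf p}=c_{\mathbf p}\mu_{\mathbf p}+O(h^{0.15})$, with $|c_{\mathbf p}|=1$.
\end{lemma}

\begin{proof}
The subprincipal symbol of $P$ vanishes. We can therefore choose the conjugations so that each one-step transfer operator has, like the model, a locally constant principal symbol relative to the symplectic half-density. Throughout the block the state lies in one coordinate chart at a time, and its slow coordinates are at most $h^{0.39}$. By Proposition~\ref{geom}, the quotient of the true and model maps for one branch has generating function $x\cdot\xi+\mathrm{const}+O(|\nu|^3)$. On these states the quotient of the operators is thus a pseudodifferential operator whose symbol is a constant plus $O(h^{1.17-1})$. There are $O(\log(1/h))$ branches in the block.
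\end{proof}

We now impose the weights by damping. Let $\delta_1=C_1\delta$, with $C_1$ large. Choose real functions $a_j$ and $b_j\ge0$ on $\cP_1$, with derivatives of order $i$ bounded by $h^{-C(i+1)\delta}$, such that
$$e^{-ia_j-b_j}=\sum_{\mathbf p}g_j(\mathbf p)\,\bar c_{\mathbf p}\,\chi_{\mathbf p}|_{\nu=0}+O(h^{2\delta}).$$
This is possible because the supports are separated, and because we may raise the modulus to at least $h^{2\delta}$ before taking logarithms. Extend these functions along the Reeb flow and then to a neighbourhood in $X$.

Let $Q_j\ge0$ be a function on $T^*X$, quadratic in the fibres, which on the energy surface near the graph of $\alpha$ is comparable to $|\nu|^2$ transported by the flow. We obtain it as a sum of squares of the momenta transverse to $\alpha$, and of the relevant position coordinates times $|p|$. In the slab over $Y(m_{j-1})$, for $j\ge2$, put
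$$\mathbf a=\phi\,a_j|p|^2,\qquad\mathbf b=\phi\,\big(b_j|p|^2+h^{-2\delta_1}Q_j\big).$$
Here $\phi\ge0$ is a bump function of arclength along the Reeb flow with integral $1$, times a cutoff to the slab. Let $\mathbf A$ and $\mathbf B\ge0$ be the corresponding semiclassical differential operators in divergence form, summed over $j$.

Consider a short pulse arriving from block $j-1$. While it crosses the slab, the propagator of $P+h\mathbf A-ih\mathbf B$ is that of $P$ composed with a pseudodifferential operator with symbol $\exp(-\int(i\mathbf a+\mathbf b))$. This symbol is $O(h^\infty)$ where $|\nu|\ge h^{\delta_1/2}$. The surviving part of the pulse follows the paths $\mathbf p$ and meets no other slab. After time $t_j$ it has returned to the cross-section, lengthened by $O(\eta)$. Up to an error $O(h^{2\delta})$ in the state, the effect on $\bar v$ is
$$\tilde A_j=\sum_{\mathbf p}g_j(\mathbf p)\,\bar c_{\mathbf p}\,\tilde\mu_{\mathbf p}\Op(\chi_{\mathbf p}\gamma_j),$$
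where $\gamma_j=1+O(h^{-2\delta_1}|\nu|^2)$ is bounded and supported in $|\nu|\le h^{\delta_1/2}$. The damped propagator is a contraction, so errors do not grow. Since $\eta\ll1/J$, the pulse stays short through all the blocks.

For an interval $I$ of blocks, write $A_I$ and $\tilde A_I$ for the ordered products.

\begin{lemma}\label{shadow}
The value $(A_J\cdots A_11)(0)$ equals the sum in \eqref{sum} up to $O(h^\infty)$. If $I$ is the union of consecutive intervals $I_1,I_2,I_3$, and $I_1,I_3$ have $2r$ stages each, then
$$A_{I_3}\tilde A_{I_2}A_{I_1}=A_I+O(h^{0.1}).$$
\end{lemma}

\begin{proof}
Expand any of these products over paths, and insert between consecutive factors a partition of unity into balls of radius $h^{0.49}$. There are polynomially many terms. A term is $O(h^\infty)$ unless the centres of its balls form an orbit up to errors $h^{0.48}$.

Let $e_j$ be the difference between such a centre and the classical orbit. The nonlinear error in a true block is $O(h^{-C\delta}|\nu|^2)$, with $|\nu|\le h^{\delta_1/2}$. By \eqref{nusmall} it is $O(h^{\delta_1/2-C\delta}(|e_j|+h^{0.49}))$. Solving for $\xi$ forwards and for $x$ backwards, we obtain for large $C_1$
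$$|e_j|\le C\beta^{-m}\max_{|i-j|\le1}|e_i|+h^{0.47}.$$

For the first assertion this inequality also holds at both ends, by the boundary conditions. So all $e_j$ are $O(h^{0.47})$. There the cutoffs equal $1$, and they can be removed one at a time.

For the second assertion the $e_j$ are bounded, and $\beta^{-2rKm}=O(h)$. Hence $e_j=O(h^{0.47})$ throughout $I_2$. In both products we may therefore insert cutoffs to $|\nu|\le h^{0.4}$ before each factor in $I_2$. With these cutoffs, Lemma~\ref{compare} gives $\tilde A_j=A_j+O(h^{0.15-C\delta})$.
\end{proof}

By Proposition~\ref{amp} and the first assertion, $\|A_J\cdots A_1\|\ge h^C$ with $C$ independent of $k$. Fix a large $k_1$, and divide the $k$ stages into intervals of $k_1$ stages and a remainder. If $k$ is large enough, one interval $I$ has $\|A_I\|\ge h^\delta$.

Choose a unit vector $v_0$ nearly attaining this norm. Launch a short pulse $f$ with $\bar f=A_{I_1}v_0$ at the beginning of $I_2$, and let $T=\sum_{I_2}t_j$. For a pulse of bounded length, $\|\bar v\|\le C\|v\|$. The second assertion therefore gives, after normalizing $f$, a unit vector $f_1$ supported near $W_0$ with
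\begin{equation}\label{damped}
|\langle e^{-iT(P+h\mathbf A-ih\mathbf B)/h}f,f_1\rangle|\ge ch^\delta.
\end{equation}
Moreover $(P-\frac12)f=O(h)$. Since $\log(1/h)\sim2rKm\log\beta$, we have $T\ge\ell_1\log(1/h)$ if $k_1$ is large.

\subsection{Removing the damping}
Replace $-i\mathbf B$ by $\zeta\mathbf B$ in \eqref{damped}. The matrix element is holomorphic in the half disc $|\zeta|<2$, $\Im\zeta<0$, continuous up to the boundary, and bounded by $1$. The harmonic measure of the diameter at $-i$ exceeds $\frac13$. By the two-constants theorem there is a real $\zeta\in[-2,2]$ for which its modulus is at least $c^3h^{3\delta}$.

Define $\tilde g$ by $\tilde g^{-1}=g^{-1}+2h(\mathbf a+\zeta\mathbf b)$, where $g$ is the given admissible metric. Then $\tilde g-g=O(h^{1-C(\ell+1)\delta})$ in $C^\ell$. After the unitary change of density, $\tilde P=P+h\mathbf A+\zeta h\mathbf B+O(h^2)$. Taking $K$ large in terms of $\ell$ proves Proposition~\ref{slow}.\qed

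\subsection{Resonances from slow decay}
Slow decay shows that the resolvent is large somewhere in a thin strip. A further small perturbation turns this into a pole. Let $0<\gamma<1/20$, and put
$$\mathcal R=\{\lambda:\ |h\Re\lambda-1|\le\tfrac12,\ |\Im\lambda|\le\gamma\}.$$

\begin{lemma}\label{pole}
For each large $\ell$ there is $C_\ell$ with the following property. Let $\tilde g$ range over a $C^\ell$-bounded family of uniformly positive metrics, hyperbolic outside a ball $\mathcal B_1$, and let $\mathcal B_2$ be any larger ball. Suppose that $h$ is small, $\lambda_1\in\mathcal R$ is not a resonance, and $\|R(\lambda_1)\|_{L^2(\mathcal B_2)\to L^2(\mathcal B_2)}\ge h^{-C_\ell}$. Then some perturbation of $\tilde g$, supported in $\mathcal B_2\setminus W_0$ and $O(h)$ in $C^\ell$, has a resonance $\lambda$ with $|\lambda-\lambda_1|\le5$ and $\Im\lambda\ge-5\gamma$.
\end{lemma}

\begin{proof}
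Call the norm $\Lambda_1$, and put $z=\lambda_1^2+n^2/4$. For a cutoff $\chi$ equal to $1$ near $\mathcal B_1$, we have $(1-\chi)R=R_{\mathbb H}((1-\chi)-[\Delta,\chi]R)$, where $R_{\mathbb H}$ is the free resolvent. With the symmetry of $R$, this bounds its norm on a still larger ball by $h^{-C}\Lambda_1$.

Let $G_0$ be the Dirichlet Green operator of that ball, and write
$$R=\sum_{j<j_0}z^jG_0^{j+1}+Z,$$
with $j_0$ large depending on $n$. The kernel $Z(x,y)$ is symmetric and solves $(\Delta-z)Z=z^{j_0}G_0^{j_0}$. By interior elliptic estimates it is $O(h^{-C}\Lambda_1)$ in $C^3(\mathcal B_2\times\mathcal B_2)$, while $\sup|Z|\ge c\Lambda_1$. So there are two points with $|Z(x,y)|\ge c\Lambda_1/2$, at distance at least $h^C$ from each other, from $W_0$ and from $\partial\mathcal B_2$.

We perturb the density $\tilde g^{ij}\sqrt{\det\tilde g}$ by $\zeta k^{ij}$. Write $\mathsf ju=(\sqrt z\,u,\nabla u)$, using an orthonormal frame. To first order in $\zeta$, the bilinear form of $\Delta-z$ changes by the form in $\mathsf ju$ with matrix
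$$\zeta V(k),\qquad V(k)=\operatorname{diag}\big(-\operatorname{tr}k/(n-1),\,k\big).$$
If a complex matrix $Y$ satisfies $\Tr(V(k_1)YV(k_2)Y^t)=0$ for all real symmetric $k_1,k_2$, then $Y=0$. To see this, note that the identity extends to complex $k_i$. Taking both of the form $e\otimes e$ with $e\cdot e=0$ shows that the gradient block of $Y$ vanishes. Taking only one of this form removes the mixed blocks, and the last entry follows.

Apply this, with compactness, to $Y=\mathsf j_x\mathsf j_yZ(x,y)$. Let $\mathbf Z$ be the block matrix of the values of $\mathsf j\mathsf jZ$ at the four pairs formed from $x,y$. The mixed term in the trace of the square of $\operatorname{diag}(V(k_1),V(k_2))\mathbf Z$ is twice the trace just considered. After changing the sign of $k_2$ if necessary, we obtain bounded real $k_1,k_2$ for which this matrix has an eigenvalue of modulus at least $c\Lambda_1$.

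Let $k$ be $k_1$ and $k_2$ times bump functions of radius $\rho$ at $x$ and $y$. For complex $\zeta$, let $V_\zeta=\zeta V(k)+O(\zeta^2)$ be the full perturbation. The resonances of the perturbed operator are obtained from the inverse of $I+V_\zeta\,\mathsf jR(\lambda)\mathsf j^t$ on the two small balls. At $\lambda_1$, replace $\mathsf jR\mathsf j^t$ by the finite rank operator with constant kernel $\mathbf Z$. The error is
$$O(h^{-C})+O(h^{-C}\rho^{n+2}\Lambda_1),$$
whereas the product of this finite rank operator with $V(k)$ has an eigenvalue of modulus at least $c\rho^{n+1}\Lambda_1$. Take $\rho$ to be a large power of $h$, and then $C_\ell$ large. Rouch\'e's theorem for operators \cite[Appendix C]{DZ}, on a circle avoiding the boundedly many characteristic values, gives $\zeta_0=O(\rho^{-n-1}/\Lambda_1)$ for which $\lambda_1$ is a resonance.

It remains to make $\zeta$ real. On the disc $|\zeta|\le10|\zeta_0|$ the perturbation is smaller in $C^\ell$ than any prescribed power of $h$. By the self-adjoint resolvent bound it therefore has no resonances near $\lambda_1$ with $\Im\lambda\ge\gamma$. Write $\lambda-\Re\lambda_1=a+ib$, and consider the harmonic function $H=b+\gamma(b^2-a^2)$. Let $\psi(\zeta)$ be the maximum of $-10\gamma$ and of the values of $H$ at the resonances with $|a|\le4$, $|b|\le1$.

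By analytic Fredholm theory these resonances are locally the zeros of a function holomorphic in $(\zeta,\lambda)$. Those on the boundary of the rectangle have $H<-10\gamma$. Hence $\psi$ is subharmonic. It satisfies $\psi\le2\gamma$ and $\psi(\zeta_0)\ge-\gamma$. In the half disc containing $\zeta_0$, the diameter has harmonic measure at least $\frac12$ at $\zeta_0$. Thus $\psi(\zeta)\ge-4\gamma$ for some real $\zeta$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Start with an admissible metric, and fix $\ell$ and $\gamma$. Apply Proposition~\ref{slow} with $\ell_1\gamma/2>C_\ell+10$. We claim that the cutoff resolvent of $\tilde g$ cannot be holomorphic and bounded by $h^{-C_\ell}$ on $\mathcal R$.

Suppose that it is. Let $\psi$ be a cutoff to a small neighbourhood of $\frac12$, equal to $1$ near $\frac12$. Stone's formula gives
$$\langle\psi(\tilde P)e^{-iT\tilde P/h}f,f_1\rangle=\frac1{\pi i}\int_0^\infty e^{-iTh\lambda^2/2}\,\psi\Big(\frac{h^2\lambda^2}2\Big)\big\langle(R(\lambda)-R(\bar\lambda)^*)f,f_1\big\rangle\,\lambda\,d\lambda.$$
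Move the contour to $\Im\lambda=-\gamma$, using an almost analytic extension of $\psi$. The result is $O(h^{-C_\ell-2}e^{-\gamma T/2})+O(h^\infty)=O(h)$. Since $\psi(\tilde P)f=f+O(h^{1/2})$, this contradicts Proposition~\ref{slow}.

So either $\tilde g$ has a resonance in $\mathcal R$, or Lemma~\ref{pole} applies. In both cases we obtain an admissible metric, arbitrarily close to the given one in $C^\ell$, which has a resonance with $\Im\lambda\ge-5\gamma$ and arbitrarily large real part. The ball outside which the metric is hyperbolic has grown by as little as we please.

Begin with the metric of Proposition~\ref{geom}, and repeat this step with $\ell\to\infty$ and $\gamma\to0$. Resonances depend continuously on compactly supported perturbations of the metric. We can therefore choose the successive perturbations so small that they converge in $C^\infty$ with support in one ball, that the trapped set of the limit is hyperbolic, and that the resonance produced at the $j$th step subsequently moves by less than $2^{-j}$. There are no resonances with $\Re\lambda\ne0$ in the upper half plane. The limiting metric thus satisfies (i) and (ii).\qed

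\appendix
\section{Sparse vectors}

We prove Lemma~\ref{sparse}. For $k\in\cO$ put $\|k\|=2+|k|+|k'|$, and for $\mathbf k\in\cO^N$ put $c(\mathbf k)=\sum_i\log\|k_i\|$. Let $S_A\subset G^N$ consist of the vectors
$$v=\sum_{s\in\ZZ/m}\mathbf k_sB^s\qquad\text{with}\qquad\sum_sc(\mathbf k_s)\le Am.$$
This set is invariant under conjugation and change of sign, and $S_A-S_A\subset S_{2A}$. The constants $A,\Lambda_0,C$ below are independent of $r$ and $m$.

\subsection{Fourier coefficients}
Let $\chi\ge0$ be a nonzero smooth function on $\TT^2$, supported in the $\delta_0$-ball and with nonnegative Fourier coefficients. Index these by $\cO$, using the characters $e(\Tr(k\theta/\fd))$. The function $\mathsf w(z)=\prod_{s,i}\chi(\theta_s(z_i))$ is supported in $\Omega$, and
$$\mathsf w(z)=\sum_{(\mathbf k_s)}\ \prod_{s,i}\hat\chi(k_{s,i})\ \Big\langle\sum_s\mathbf k_sB^s,z\Big\rangle.$$
Thus $\hat{\mathsf w}(0)\ge\hat\chi(0)^{Nm}$. The $\ell^1$ norm of $\hat{\mathsf w}$ outside $S_A$ is at most $e^{-Am}(\sum_k\hat\chi(k)\|k\|)^{Nm}$. Fix $A$ so large that this is less than $\hat{\mathsf w}(0)/2$. Then $S_A$ carries at least three quarters of $\|\hat{\mathsf w}\|_2^2$.

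\subsection{Digits}
Extend $\mathbf k_s$ periodically. Summing geometric series gives
\begin{equation}\label{orbit}
\theta_{-t}(v)=\Big(\sum_{s<t}\mathbf k_sB^{s-t},\ -\sum_{s\ge t}\mathbf k_s'B^{t-s}\Big)\in(\TT^2)^N.
\end{equation}
Put $\Lambda_0=3A(8N+2)$. Call $t$ \emph{good} if $\sum_{|s-t|\le j}c(\mathbf k_s)\le\Lambda_0(2j+1)$ for every $j\ge0$. By the maximal inequality, for $v\in S_A$ all but $m/(8N+2)$ values of $t$ are good. For $v\in S_{2A}$ at least one value is good.

Since $\sum_k\|k\|^{-3}<\infty$, there are at most $C^{j+1}$ possibilities for $(\mathbf k_s)_{|s-t|\le j}$ when $t$ is good. For large $B$ the other terms of \eqref{orbit} contribute at most $B^{-j/2}$. Thus, for good $t$,
\begin{equation}\label{cover}
\theta_{-t}(v)\text{ lies within }B^{-j/2}\text{ of a set }E_j\text{ with }|E_j|\le C^{j+1},
\end{equation}
where $E_j$ is independent of $v$, $t$ and $m$. Take $j=2$. A lift of $\theta_{s-1}$, known to within $1/B$, determines the digit vector $B\theta_{s-1}-\theta_s$ up to boundedly many choices. This defines $\mathcal A$, and proves (a) for any subset of $S_A$.

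\subsection{The homomorphism}
If $v\in S_{2A}$ has order $j_1$ in $G^N$, the points $\theta_{-t}(v)$ are $j_1$-torsion points. Such points are $1/j_1$-separated, and any one of them determines $v$. Use \eqref{cover} with the least $j$ such that $B^{j/2}>2j_1$. For large $B$ it shows that $S_{2A}$ has at most $Cmj_1$ elements of order $j_1$.

A uniformly random homomorphism $G^N\to G$ kills such an element with probability at most $1/j_1$. Indeed, the image of the element is uniformly distributed on a subgroup containing all its coordinates. The number of divisors of $|G|$ is $M^{o(1)}$. Hence some homomorphism $\sigma$ has $|S_{2A}\cap\ker\sigma|\le M^{o(1)}$.

The fibres of $\sigma$ in $S_A$ then have at most $M^{o(1)}$ elements. Form $S$ by choosing in each fibre a point where $|\hat{\mathsf w}|$ is largest. Let $\mathsf w_S$ have Fourier transform $p=\hat{\mathsf w}1_S$. With the normalized norm on $G^N$,
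$$\langle\sK p,p\rangle_{\ell^2}=\|1_\Omega\mathsf w_S\|^2\ge\frac{|(\mathsf w_S,\mathsf w)|^2}{\|\mathsf w\|^2}=\frac{\|p\|_2^4}{\|\hat{\mathsf w}\|_2^2}\ge M^{-o(1)}\|p\|_2^2.$$
This proves (b).\qed

\begin{thebibliography}{99}

\bibitem{BT} A. V. Bolsinov and I. A. Taimanov, \emph{Integrable geodesic flows with positive topological entropy}, Invent. Math. \textbf{140} (2000).

\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. \textbf{187} (2018).

\bibitem{BGH} N. Burq, C. Guillarmou and A. Hassell, \emph{Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem{Chen} X. Chen, \emph{Resolvent and spectral measure on non-trapping asymptotically hyperbolic manifolds III}, Ann. Inst. H. Poincar\'e C \textbf{35} (2018).

\bibitem{CH1} X. Chen and A. Hassell, \emph{Resolvent and spectral measure on non-trapping asymptotically hyperbolic manifolds I}, Comm. Partial Differential Equations \textbf{41} (2016).

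\bibitem{CH2} X. Chen and A. Hassell, \emph{Resolvent and spectral measure on non-trapping asymptotically hyperbolic manifolds II}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem{Co} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann. of Math. \textbf{202} (2025).

\bibitem{Cu} T. Cunningham, \emph{Microlocal analysis and spectral gap for complex hyperbolic manifolds}, arXiv:2609.28853.

\bibitem{DN} R. Devaney and Z. Nitecki, \emph{Shift automorphisms in the H\'enon mapping}, Comm. Math. Phys. \textbf{67} (1979).

\bibitem{DZa} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical Theory of Scattering Resonances}, Amer. Math. Soc., 2019.

\bibitem{FND} F. Faure, S. Nonnenmacher and S. De Bi\`evre, \emph{Scarred eigenstates for quantum cat maps of minimal periods}, Comm. Math. Phys. \textbf{239} (2003).

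\bibitem{HSTZ} X. Huang, C. D. Sogge, Z. Tao and Z. Zhang, \emph{Lossless Strichartz and spectral projection estimates on unbounded manifolds}, arXiv:2504.07238.

\bibitem{Ik} M. Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier \textbf{38} (1988).

\bibitem{JZZ} L. Jin, A. Zhang and H. Zhang, \emph{Quantitative FUP and spectral gap for quasi-Fuchsian group}, arXiv:2601.19663.

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge Univ. Press, 1995.

\bibitem{KM} J. R. Klauder and P. Maraner, \emph{Dynamics as shadow of phase space geometry}, Ann. Physics \textbf{253} (1997).

\bibitem{MM} R. Mazzeo and R. B. Melrose, \emph{Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature}, J. Funct. Anal. \textbf{75} (1987).

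\bibitem{MSV} R. B. Melrose, A. S\'a Barreto and A. Vasy, \emph{Analytic continuation and semiclassical resolvent estimates on asymptotically hyperbolic spaces}, Comm. Partial Differential Equations \textbf{39} (2014).

\bibitem{NC} M. A. Nielsen and I. L. Chuang, \emph{Quantum Computation and Quantum Information}, Cambridge Univ. Press, 2000.

\bibitem{NZ} S. Nonnenmacher and M. Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. \textbf{203} (2009).

\bibitem{SZ} J. Sj\"ostrand and M. Zworski, \emph{Quantum monodromy and semi-classical trace formulae}, J. Math. Pures Appl. \textbf{81} (2002).

\bibitem{Tao} Z. Tao, \emph{Spectral gap for surfaces of infinite volume with negative curvature}, arXiv:2403.19550.

\bibitem{Vac} L. Vacossin, \emph{Spectral gap for obstacle scattering in dimension 2}, Anal. PDE \textbf{17} (2024).

\bibitem{Vasy} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces}, Invent. Math. \textbf{194} (2013).

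\bibitem{Ve} E. Vesentini, \emph{On the subharmonicity of the spectral radius}, Boll. Un. Mat. Ital. (4) \textbf{1} (1968).

\bibitem{Wang} Y. Wang, \emph{Resolvent and radiation fields on asymptotically hyperbolic manifolds}, arXiv:1410.6936.

\bibitem{Zbook} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

\bibitem{Zw} M. Zworski, \emph{Mathematical study of scattering resonances}, Bull. Math. Sci. \textbf{7} (2017).

\end{thebibliography}
\end{document}
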